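# The asymptotic dimension of $\mathrm{Aut}(F_n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\mathrm{Aut}(F_n)$ has asymptotic dimension $2n-2$. A thick–thin decomposition of compactified Outer space gives a finite bound. An obstruction argument, valid for all countable groups, lowers any finite bound to the cohomological dimension plus one. A condition on top cohomology removes the extra one. We also compute the asymptotic dimension of arithmetic subgroups of semisimple groups, and show that the fundamental group of a closed aspherical $d$-manifold has asymptotic dimension $d$ or $\infty$.

## Introduction

Our main result is the following computation.

**Theorem A.** *For $n\ge 2$ we have $\operatorname{asdim}\mathrm{Aut}(F_n)=2n-2$. Moreover, $2n-3\le\operatorname{asdim}\mathrm{Out}(F_n)\le 2n-2$.*

For $\mathrm{Out}(F_n)$ with $n\geq3$ we do not decide between the two values.

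The exact value comes from a general theorem. Let $G$ be a group of type FP and cohomological dimension $d$. Call $G$ *arboreal* if the $G$-module $H^d(G;\mathbb ZG)$ is generated by images of $A$-equivariant maps
$$H^1(A;\mathbb ZA)\to H^d(G;\mathbb ZG),$$
where $A$ ranges over the finitely generated free subgroups of $G$, cyclic ones included.

**Theorem B.** *Let $G$ be a countable group with $\operatorname{asdim}G<\infty$ and $\operatorname{cd}G=d$, where $1\le d<\infty$.*

*(a) We have $\operatorname{asdim}G\le d+1$.*

*(b) If $G$ is of type FP and arboreal, then $\operatorname{asdim}G=d$.*

**Corollary C.** *(a) Let $\mathbf G$ be a connected semisimple $\mathbb Q$-group with symmetric space $X$. Its arithmetic subgroups have asymptotic dimension $\dim X-\operatorname{rank}_{\mathbb Q}\mathbf G$. In particular, $\operatorname{asdim}\mathrm{SL}_n(\mathbb Z)=n(n-1)/2$.*

*(b) If $M$ is a closed aspherical manifold, then $\operatorname{asdim}\pi_1M$ is $\dim M$ or $\infty$.*

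*Cohomological dimension.* For groups of type FP one has $\operatorname{cd}\le\operatorname{asdim}$, see [Dr]. Equality is known for torsion-free hyperbolic groups [BM, BL], polycyclic groups [DS] and cocompact lattices [CG]. For arithmetic groups, Ji [Ji] placed the asymptotic dimension between $\dim X-\operatorname{rank}_{\mathbb Q}\mathbf G$ and $\dim X$. Sapir [Sa] showed that the value $\infty$ occurs in Corollary C(b).

*Automorphisms of free groups.* Mapping class groups have finite asymptotic dimension [BBF], and $\mathrm{Out}(F_n)$ is boundary amenable [BGH]. The question whether $\operatorname{asdim}\mathrm{Out}(F_n)$ is finite appears in [BHW, Be]. Theorem B needs finiteness as an input. We know of no published proof, so we include one.

*Thick and thin.* That proof follows the plan that Bartels and Bestvina [BB] use for the Farrell–Jones Conjecture. One covers the group in parts, according to the position of a point in a compactification. The thin part is covered using stabilizers of smaller complexity, and the thick part using geodesic rays. Here a tree is thin if it has a simplicial edge, and the rays lie in the trees themselves.

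The model is $\mathrm{SL}_2(\mathbb Z)$ acting on the circle. Treat the rational points one at a time, at rapidly increasing scales, and remove a small neighborhood of each. What remains is a compact set of irrational points. Its compactness replaces the projection estimates of [BB].

We organize this by coarse versions of the sum and addition theorems of dimension theory. Bestvina, Horbez and Wade [BHW] applied the classical versions to stratified spaces of trees. An induction over stabilizers is also central to [BGH].

*Sketch of proof of Theorem B.* Take a slowly varying map from $G$ to an $m$-dimensional complex. The obstruction to pushing it off an $m$-simplex is an integral cocycle. To keep the map slowly varying, we need a primitive whose bound does not depend on the scale. The role of bounded integral cochains here is due to Dranishnikov [Dr], whose paper is the closest earlier work.

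For $m>d$, averaging gives a bounded real primitive. For $m>d+1$ it can be rounded to an integral one, as in quantitative topology [CDMW]. For $m=d+1$ a class in top cohomology obstructs the rounding. We make that class small, modulo integral classes, by spreading it along Cayley trees of free subgroups.

*Outline by sections.* Section 1 states two axioms, and Sections 2 and 3 construct covers from them. Section 4 proves Theorem B and Corollary C. Section 5 reviews trees. Sections 6 and 7 treat the thin and thick parts, and Section 8 proves Theorem A.

## 1. Axioms

Metrics may take the value $\infty$. A set or tuple is *$r$-small* if it has diameter at most $r$. A partition has *$r$-multiplicity* at most $m$ if every $r$-small set meets at most $m$ pieces. Its *mesh* is the supremum of the diameters of its pieces.

An *$(r,\varepsilon)$-map* is a map $f$ to a simplicial complex such that $\|f(x)-f(y)\|_1\le\varepsilon$ whenever $\operatorname{dist}(x,y)\le r$, and such that preimages of open stars of vertices are uniformly bounded. The following are equivalent [BD]:

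- $\operatorname{asdim}X\le m-1$;
- for every $r$ there is a partition of $X$ of finite mesh and $r$-multiplicity at most $m$;
- for all $r,\varepsilon>0$ there is an $(r,\varepsilon)$-map from $X$ to a complex of dimension at most $m-1$.

Countable groups carry proper left-invariant metrics. Their asymptotic dimension is monotone under inclusion, unchanged in finite index, and subadditive in extensions [DS].

Let $p\colon X\to\Delta$ be any map from a metric space to a compact metrizable space. For compact $K\subseteq\Delta$, write $\mu(K)\le m$ if for every $r$ there is an open $U\supseteq K$ such that $p^{-1}U$ has a partition of finite mesh and $r$-multiplicity at most $m$.

**Axiom 1.1 (Strata).** There are a function $\nu\colon K\to\{0,\dots,N\}$ and a countable family of pairs $(C,k)$, with $C\subseteq K$ closed, such that:

- (S1) $\nu\ge k$ on $C$;
- (S2) every $T\in K$ lies in $C$ for some pair $(C,\nu(T))$;
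- (S3) $\mu(K')\le m$ for every compact $K'\subseteq C\cap\nu^{-1}(k)$.

**Proposition 1.2.** *Axiom 1.1 implies $\mu(K)\le(N+1)m$.*

A *$k$-cochain* on a countable group $G$ is a function $G^{k+1}\to\mathbb R$. We write $\delta$ for the usual coboundary and $N_R(Y)$ for the $R$-neighborhood of $Y$.

**Axiom 1.3 (Bounded primitives in degree $m$).** For every $R$ there are $R'\ge R$ and $\varepsilon>0$ with the following property. Let $Y\subseteq G$ be finite, $o$ an integral $m$-cochain, $\omega$ an $m$-cochain and $\gamma$ an $(m-1)$-cochain. Suppose that on $R'$-small tuples
$$\delta o=0,\qquad o=\omega+\delta\gamma,\qquad|\omega|\le\varepsilon,\qquad|\gamma|\le m,$$
and $o,\omega,\gamma$ vanish unless the tuple lies in $Y$. Then there is an integral $(m-1)$-cochain $b$ such that on $R$-small tuples
$$\delta b=o,\qquad|b|\le2m+2,$$
and $b$ vanishes unless the tuple lies in $N_{R'}(Y)$.

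**Proposition 1.4.** *Let $m\ge2$. If $\operatorname{asdim}G\le m$ and Axiom 1.3 holds in degree $m$, then $\operatorname{asdim}G\le m-1$.*

## 2. Covers from strata

We use a one-scale form of the finite union theorem [BD].

**Lemma 2.1.** *Suppose that $X_1$ has a partition of mesh at most $M_1$ and $r$-multiplicity at most $m$. Suppose that $X_2$ has one of mesh at most $M_2$ and $(2M_1+3r)$-multiplicity at most $m$. Then $X_1\cup X_2$ has a partition of mesh at most $M_2+2M_1+2r$ and $r$-multiplicity at most $m$.*

*Proof.* Remove $X_2$ from $X_1$. If a piece $P$ of $X_1$ has a point within $r$ of a point of $X_2$, choose such a point $z_P\in X_2$ and add $P$ to the piece containing $z_P$. This gives the mesh bound.

Let $B$ be $r$-small. If $B$ misses $X_2$, it meets at most $m$ new pieces. Otherwise every $P$ meeting $B$ has been attached. The corresponding points $z_P$, together with $B\cap X_2$, form a $(2M_1+3r)$-small set. Again $B$ meets at most $m$ new pieces. ∎

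*Proof of Proposition 1.2.* We show by induction on $k$ that every compact $K_0\subseteq\{\nu\le k\}$ has $\mu(K_0)\le(k+1)m$. The case $k=-1$ is empty.

Enumerate the sets $K_0\cap C$, for pairs $(C,k)$, as $K_1,K_2,\dots$. They cover $K_0\cap\nu^{-1}(k)$ and satisfy $\mu(K_i)\le m$. Fix $r$. By Lemma 2.1 we can successively choose open sets $U_i\supseteq K_i$ such that every $p^{-1}(U_1\cup\dots\cup U_i)$ has a partition of finite mesh and $r$-multiplicity at most $m$.

The compact set $K_0\setminus\bigcup_iU_i$ lies in $\{\nu\le k-1\}$. By induction it has an open neighborhood $U'$ whose preimage has a partition of finite mesh and $r$-multiplicity at most $km$. Finitely many $U_i$, together with $U'$, cover $K_0$. The two multiplicities add up to at most $(k+1)m$. ∎

## 3. Covers from bounded primitives

This section proves Proposition 1.4.

### 3.1. Model maps

Let $\triangle^k$ be the standard ordered simplex. For each simplicial map $a\colon\triangle^{m-1}\to\partial\triangle^m$ and each integer $|k|\le2m+2$, fix a continuous map $a_k\colon\triangle^{m-1}\to\partial\triangle^m$ that agrees with $a$ on the boundary and differs from it by degree $k$. Take $a_0=a$.

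Given a simplicial map $a\colon\triangle^m\to\triangle^m$, modify it on the $i$-th face in this way, using an integer $k_i$. The resulting self-map of $\partial\triangle^m$ has degree $\deg a+\sum(-1)^ik_i$. Whenever this is zero, fix an extension $\triangle^m\to\partial\triangle^m$.

There are finitely many of these *model maps*. Choose $0<\eta<1/(2m)$ such that each of them sends points at distance at most $\eta$ to points at distance less than $1/(2m)$. The number $\eta$ depends only on $m$.

### 3.2. The scales

Fix $r$, and choose an $(r,\eta)$-map $g\colon G\to L$ with $\dim L\le m$. We may assume that $L$ is the union of the carriers of the points $g(x)$. Let $M$ bound the diameters of the preimages of open stars. For each vertex $u$ choose a point $j(u)$ in the preimage of its open star. Order the vertices of $L$. Then $j$ sends simplices to $R$-small tuples, where $R=2M$, so cochains on $G$ pull back to $L$.

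Take $R',\varepsilon$ from Axiom 1.3 and put $\theta=1/(2m+2)$. Choose a $(2R',\min(\varepsilon,\theta)/4)$-map $f\colon G\to E$ with $\dim E\le m$. Write $f_w$ for its barycentric coordinates, and let $v(x)$ be a vertex at which $f_w(x)$ is maximal. Thus $f_{v(x)}(x)\ge2\theta$.

Let $\psi(x)$ be the probability vector proportional to $(\max(0,f_w(x)-\theta))_w$. The mass before normalization is at least $1/2$, so
$$\|\psi(x)-\psi(y)\|_1\le4\|f(x)-f(y)\|_1.$$
The support of $\psi(x)$ contains $v(x)$. For an $R'$-small tuple $(x_i)$, the supports of all $\psi(x_i)$ lie in the carrier of $f(x_0)$. In particular, $v\circ j$ defines a simplicial map $\kappa\colon L\to E$.

### 3.3. The obstruction

Let $\sigma$ be an $m$-simplex of $E$ with a fixed ordering. Let $e$ be the alternating function of $m+1$ vertices that is $1$ on $\sigma$ and vanishes off its permutations. Extend $e$ multilinearly to probability vectors, and put
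$$o(x_0,\dots,x_m)=e(vx_0,\dots,vx_m),\qquad\omega(x_0,\dots,x_m)=e(\psi x_0,\dots,\psi x_m),$$
$$\gamma(x_0,\dots,x_{m-1})=\sum_i(-1)^ie(\psi x_0,\dots,\psi x_i,vx_i,\dots,vx_{m-1}).$$

We check the hypotheses of Axiom 1.3 on $R'$-small tuples. Since $\dim E\le m$, the function $e$ is a cocycle on each simplex of $E$. Hence $\delta o=0$, and the prism formula gives $\delta\gamma=o-\omega$. Clearly $|\gamma|\le m$. As $e$ is alternating, $|\omega|\le\|\psi x_0-\psi x_1\|_1\le\varepsilon$.

If one of the three cochains is nonzero on a tuple, every vertex of $\sigma$ lies in the support of some $\psi x_i$. The tuple then lies in the finite set
$$Y_\sigma=\{x: f_w(x)>\theta/2\text{ for all }w\in\sigma\}.$$
Let $b_\sigma$ be the primitive supplied by the axiom.

### 3.4. The new cover

Call a simplex $\tau$ of $L$ *$\sigma$-active* if $j$ sends one of its vertices into $N_{R'}(Y_\sigma)$. In that case $f\circ j$ sends all its vertices to the interior of $\sigma$. So $\kappa(\tau)\subseteq\sigma$, and $\tau$ is active for only one $\sigma$. A simplex is $\sigma$-active if it maps onto $\sigma$, or if it contains a face on which $b_\sigma\ne0$.

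Modify $\kappa$ on each $\sigma$-active $(m-1)$-simplex $\tau$, using the model map for $-b_\sigma(\tau)$. On the boundary of a $\sigma$-active $m$-simplex the new degree is $o-\delta b_\sigma=0$, so we can fill in by a model map. Elsewhere keep $\kappa$. This defines
$$\kappa'\colon L\to E^{(m-1)}.$$

Put $f'=\kappa'\circ g$, and let $\operatorname{dist}(x,y)\le r$. The normalized coordinatewise minimum of $g(x)$ and $g(y)$ lies in both carriers and is within $\eta$ of both points. Hence $\|f'(x)-f'(y)\|_1<1/m$.

Partition $G$ according to a vertex at which $f'(x)$ has maximal coordinate. That coordinate is at least $1/m$. So all labels on an $r$-small set containing $x$ belong to the carrier of $f'(x)$, and the $r$-multiplicity is at most $m$. If $f'_w(x)>0$, then $x$ is within $M$ of $\{f_w>0\}$, so the mesh is finite. ∎

## 4. Verification of the primitive axiom

### 4.1. Spreading

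We write $a=\lfloor a\rfloor+\{a\}$ for integral and fractional parts.

**Lemma 4.1.** *Let $t$ be a finitely supported real $1$-cochain on a locally finite forest, and let $N\ge1$ be an integer. Then $t=y+\delta\alpha+e$, where $y$ is integral, $|e|\le1/N$, and $y,\alpha,e$ are supported within $N+1$ of $\operatorname{supp}t$.*

*Proof.* Write $t=\delta a$. Let $Z$ be the set of vertices at distance more than $N$ from $\operatorname{supp}t$. Points of $Z$ at distance at most $2N$ have the same value of $a$. If $\operatorname{dist}(x,Z)<N$, choose a nearest $z\in Z$ and put
$$\varphi(x)=\{a(z)\}\,\bigl(1-\operatorname{dist}(x,Z)/N\bigr).$$
Otherwise put $\varphi(x)=0$. Then $|\delta\varphi|\le1/N$, and $\varphi=\{a\}$ on $Z$. Take $y=\delta\lfloor a\rfloor$, $\alpha=\{a\}-\varphi$ and $e=\delta\varphi$. ∎

If $\operatorname{cd}G=d$, every free resolution of $\mathbb Z$ has a $G$-endomorphism that is homotopic to the identity and vanishes above degree $d$. To obtain one, factor through a projective resolution of length $d$.

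Suppose that $G$ is of type FP. Fix a resolution $P_*$ by finitely generated free modules, with such an endomorphism $\pi_P$. Each $P_k$ has a $\mathbb Z$-basis of *cells*, consisting of finitely many copies of $G$. The finitely supported integral cochains $C^*_c$ on these cells compute $H^*(G;\mathbb ZG)$.

**Lemma 4.2.** *Let $G$ be arboreal. For every $\eta>0$ there is $D$ such that every finitely supported real $d$-cochain $t$ on $P_*$ satisfies*
$$\pi_P^*t=y+\delta\alpha+e,$$
*where $y$ is an integral cocycle, $|e|\le\eta$, and $y,\alpha,e$ are supported within $D$ of $\operatorname{supp}t$.*

*Proof.* The map $\pi_P^*$ sends $C^d_c$ into the cocycles and onto $H^d(G;\mathbb ZG)$. This module is therefore finitely generated, so finitely many maps from free subgroups $A_i$ suffice to generate it. Induce the Cayley trees of the $A_i$ up to $G$. We obtain a forest $\mathbb T$ with a free cocompact $G$-action and a surjection $H^1_c(\mathbb T)\to H^d(G;\mathbb ZG)$.

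By freeness this lifts to a $G$-map $\Phi$ from $C^1_c(\mathbb T)$ to the $d$-cocycles, with $\Phi\delta=\delta\Phi_0$ for a $G$-map $\Phi_0$. By surjectivity and freeness there are $G$-maps $\Psi,\Psi'$ with
$$\pi_P^*=\Phi\Psi+\delta\Psi'\quad\text{on }C^d_c.$$
All these maps are finite matrices over $\mathbb ZG$. They extend to real cochains, are bounded for the supremum norm, and move supports a bounded distance. Apply Lemma 4.1 to $\Psi t$ with $N$ large, and then apply $\Phi$. ∎

### 4.2. Proof of Theorem B

Let $C_k=\mathbb Z[G^{k+1}]$ be the bar resolution. Choose a $G$-chain map $\pi$ vanishing above degree $d$, and a $G$-homotopy $h$ with $1-\pi=\partial h+h\partial$. In the FP case take $\pi=\beta\pi_P\iota$, where $\iota\colon C_*\to P_*$ and $\beta\colon P_*\to C_*$ are comparison maps.

There are finitely many orbits of $R$-small tuples of a given length. So each of $\pi,h,\iota$ sends such a tuple to a sum of boundedly many tuples or cells at bounded distance. The bounds depend only on $R$ and the degree.

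We verify Axiom 1.3 for $m\ge d+2$, and for $m=d+1$ when $G$ is arboreal. Fix $R$, and take $R'$ large and $\varepsilon$ small in terms of these bounds. We first claim that
$$\pi^*\gamma=y+\delta\alpha'+e,\tag{1}$$
where $y$ is an integral cocycle and, on $R$-small tuples, $|e|\le1$ and $y,\alpha',e$ are supported within a distance of $Y$ that depends only on $R$.

For $m\ge d+2$ we have $\pi^*\gamma=0$. For $m=d+1$, the cochain $\beta^*\gamma$ is supported in a bounded neighborhood of $Y$. Apply Lemma 4.2 to it, with $\eta$ small in terms of $R$, and pull back by $\iota$. This proves (1).

Put
$$\alpha=\alpha'+h^*\gamma,\qquad b=h^*o+y+\delta\lfloor\alpha\rfloor.$$
The cochain $b$ is integral and has the required support. On $R$-small tuples, $\pi^*o=0$ and $h^*\delta o=0$, so $\delta b=o$. On the same tuples,
$$\gamma-\pi^*\gamma=\delta h^*\gamma+h^*o-h^*\omega.$$
Together with (1) this gives
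$$b=\gamma+h^*\omega-e-\delta\{\alpha\}.$$
For small $\varepsilon$ we have $|h^*\omega|\le1$, and so $|b|\le m+1+1+m$. Proposition 1.4 now yields both upper bounds.

We recall the proof of the lower bound in (b), compare [Dr]. Suppose that $\operatorname{asdim}G<d$. Choose $R$ such that $\beta$ sends cells of dimension at most $d$ to sums of $R$-small tuples. Take a partition of finite mesh and $R$-multiplicity at most $d$, and a representative of each piece.

Define a chain map $u$ on $C_*$ as follows. Replace each entry by its representative, sort the entries with sign for a fixed total order, and kill tuples with repetitions. By acyclic carriers, $u$ is homotopic to the identity through a homotopy that uses only the original entries and their representatives. Thus $\iota u\beta$ vanishes on $P_d$, and is homotopic to the identity by a homotopy that moves cells of dimension at most $d$ a bounded distance. Hence $H^d(G;\mathbb ZG)=0$, contradicting [Br, VIII.6.7]. ∎

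### 4.3. Arboreal groups

**Lemma 4.3.** *Let $1\to A\to G\to Q\to1$ be exact, with $A$ finitely generated free, $Q$ of type FP and $\operatorname{cd}G=\operatorname{cd}Q+1$. Then $G$ is arboreal.*

*Proof.* The group $G$ is of type FP. The Hochschild–Serre spectral sequence gives
$$H^d(G;\mathbb ZG)=H^{d-1}(Q;H^1(A;\mathbb ZG)).$$
Compute the right side with a finite projective resolution of length $d-1$. As a $G$-module, it is then a quotient of a finite sum of copies of $H^1(A;\mathbb ZG)$. That module is induced from $H^1(A;\mathbb ZA)$. ∎

*Proof of Corollary C.* (b) Here $H^d(G;\mathbb ZG)=\mathbb Z$. Take for $A$ any infinite cyclic subgroup that preserves orientation.

(a) The asymptotic dimension is finite by [Ji]. Pass to a torsion-free, orientation-preserving subgroup $G$ of finite index, and put $q=\operatorname{rank}_{\mathbb Q}\mathbf G$. The case $q=0$ follows from (b).

Let $q\ge1$. By Borel–Serre [BS], $G$ is of type FP with $d=\dim X-q$, and $H^d(G;\mathbb ZG)$ is the reduced top homology of the rational Tits building. By the Solomon–Tits theorem, this homology is generated by the classes of apartments.

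Fix an apartment, with maximal split torus $S$. By [BT, Théorème 7.2] there is a $\mathbb Q$-homomorphism $\mathrm{SL}_2\to\mathbf G$ with finite kernel that sends the diagonal torus into $S$, the upper unipotent group into a root group, and the Weyl element $s$ to the corresponding reflection.

Let $c$ be the signed sum of the chambers in the half-apartment of this root. The upper triangular subgroup fixes $c$, and the class of the apartment is $c-sc$. So $g\infty\mapsto gc$ defines an equivariant map from $\mathbb Z[\mathbb P^1(\mathbb Q)]$ to the top chains of the building.

The sums of degree zero are generated by translates of $[\infty]-[0]$. They therefore map to cycles, among them our apartment class. The preimage of $G$ contains a free subgroup $A$ of finite index in $\mathrm{SL}_2(\mathbb Z)$. It injects into $G$, and the sums of degree zero form $H^1(A;\mathbb ZA)$. Thus $G$ is arboreal. ∎

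## 5. Preliminaries on trees

Let $F=F_n$ with $n\ge2$. A *tree* now means an $\mathbb R$-tree, not a point, with a minimal very small isometric $F$-action. Very small means that arc stabilizers are trivial or maximal cyclic, and that tripod stabilizers are trivial. An *edge* is a maximal open arc without branch points. We use four known facts.

- **(T1)** A tree is determined by its translation length function $\ell_T$. The space $\overline{cv}\subseteq\mathbb R^F$ of trees is projectively compact, and its topology is the equivariant Gromov–Hausdorff topology [CM, CL, Pa].
- **(T2)** A tree has at most $2n-2$ orbits of branch points. If its arc stabilizers are trivial, then
$$\sum_{y\in T/F}\bigl(2\operatorname{rk}F_y+v(y)-2\bigr)\le2n-2.$$
Here $v(y)$ counts the $F_y$-orbits of directions at $y$, and all terms are nonnegative [GaL, §III].
- **(T3)** A tree without edges has dense orbits and trivial arc stabilizers [Ho, Theorem 4.16 and Proposition 4.17].
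- **(T4)** If $\ell_T=\ell_{T'}+\ell_{T''}$ for trees $T,T',T''$, then there is a continuous equivariant surjection $T\to T'$ that preserves alignment [GL2, Appendix A].

### 5.1. Edges

A *splitting* is a simplicial tree with one orbit of edges, of length one. There are countably many splittings. If $e$ is an edge of $T$, the orbit of a point of $e$ is dual to a splitting $\Sigma_e$. Let $\mathcal S(T)$ be the set of these splittings.

**Lemma 5.1.** *We have $|\mathcal S(T)|\le3n-3$. Moreover, $\Sigma\in\mathcal S(T)$ if and only if, for some integer $j\ge1$, the tree $T$ lies in the closed set*
$$C(\Sigma,j)=\{T:\ell_T-\ell_\Sigma/j\in\overline{cv}\cup\{0\}\}.$$

*Proof.* Consider the simplicial tree dual to $k$ orbits of edges. Each of its vertices contains a branch point of $T$. So the quotient graph has at most $2n-2$ vertices, and it has rank at most $n$. Hence $k\le3n-3$.

Shortening $e$ shows that $T\in C(\Sigma_e,j)$ for large $j$. Conversely, let $T\in C(\Sigma,j)$. By (T4) there is a continuous alignment-preserving map $f\colon T\to\Sigma$. Suppose that $f(y)$ lies in an open edge $e'$. By minimality, each direction at $y$ contains a point mapped to a vertex. Two such points in different directions map to opposite sides of $f(y)$. So $y$ is not a branch point.

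Thus the connected open set $f^{-1}(e')$ lies in an edge $e$. It meets the orbit of $y$ only in $y$, and therefore $\Sigma=\Sigma_e$. ∎

### 5.2. Rays

A *triple* $\tau=(g_1,g_2,g_3)$ consists of pairwise noncommuting elements of $F$. It is *defined* at $T$ if all $g_i$ are hyperbolic in $T$. This is an open condition.

The attracting ends are then distinct. Otherwise $[g_i,g_j]$ and its conjugate by $g_i$ would fix a common ray, which would put $[g_i,g_j]$ in the maximal cyclic group containing $g_i$. The *legs* of $\tau$ are the rays from the median of the three ends to those ends. Write $\rho_T^\tau\colon[0,\infty)\to T$ for the first leg. Conjugating $\tau$ translates its legs.

**Lemma 5.2.** *The function $(T,t,t')\mapsto d_T(\rho_T^\tau(t),\rho_T^{\tau'}(t'))$ is continuous where it is defined.*

*Proof.* Let $T_i\to T$ and $y\in T$. By (T1) there are $y_i\in T_i$ with $d(y_i,gy_i)\to d(y,gy)$ for all $g$. For hyperbolic $g$, the segment $[y,g^ky]$ follows the ray to the attracting end for length at least $k\ell(g)$. So the Gromov products at $y_i$ of the six ends converge, in $[0,\infty]$, to those at $y$. The distance in question is a continuous function of these products and of $t,t'$. ∎

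## 6. The thin part

### 6.1. Complexity

Let $\Gamma\le\mathrm{Out}(F)$. Call $c\in F$ *periodic* if its conjugacy class has finite $\Gamma$-orbit, and write $\Gamma_c$ for the stabilizer of that class. Let $b(\Gamma)\le n$ be the codimension in $H_1(F;\mathbb Q)$ of the span of the periodic elements.

For each rank fix a Schottky representation $\chi\colon F\to\mathrm{SL}_2(\mathbb C)$. Let $V(\Gamma)$ be the Zariski closure of $\{\chi\circ\varphi:[\varphi]\in\Gamma\}$ in $\mathrm{SL}_2(\mathbb C)^n$. The *complexity* of $\Gamma$ is
$$(n,\ b(\Gamma),\ \dim V(\Gamma)),$$
ordered lexicographically. Only finitely many complexities lie below a given one.

Throughout Sections 6 and 7, assume that **all groups of smaller complexity than $\Gamma$ have asymptotic dimension at most $m-1$.** Part (a) below plays the role of the chain condition for McCool groups in [GL1].

**Lemma 6.1.** *(a) If $c$ is not periodic, then $\operatorname{asdim}\Gamma_c\le m-1$.*

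*(b) If all periodic elements are elliptic in a splitting $\Sigma$, then its stabilizer in $\Gamma$ has asymptotic dimension at most $2m$.*

*Proof.* (a) Clearly $b(\Gamma_c)\le b(\Gamma)$. Suppose that $\dim V(\Gamma_c)=\dim V(\Gamma)$. Then the trace of $c$ is constant on some irreducible component of $V(\Gamma)$. This component contains a point $\chi\circ\varphi$, and it is preserved by a finite index subgroup of the preimage of $\Gamma$ in $\mathrm{Aut}(F)$. So infinitely many conjugacy classes have the same trace under $\chi$. This is impossible in a Schottky group. Hence $\Gamma_c$ has smaller complexity.

(b) A subgroup of index at most two in the stabilizer maps to the product of the outer automorphism groups of the one or two vertex groups. The kernel is virtually contained in the group of twists [Le, §§2–3]. Since the edge group is trivial or maximal cyclic, the group of twists is a product of at most two free groups. It therefore suffices to show that the image in each factor has smaller complexity.

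In an amalgam over a maximal cyclic group, neither vertex group is cyclic. Counting Euler characteristics then shows that all vertex groups have rank less than $n$, except when
$$F=\langle A,t\mid tct^{-1}=c'\rangle,\qquad c\neq1,\qquad\operatorname{rk}A=n.$$

In this case let $\Gamma_A\le\mathrm{Out}(A)$ be the image. The map $H_1(A;\mathbb Q)\to H_1(F;\mathbb Q)$ has image of codimension one. Its kernel is spanned by $c-c'$, and both $c$ and $c'$ are $\Gamma_A$-periodic.

Every $\Gamma$-periodic element is conjugate into $A$. It is then $\Gamma_A$-periodic, because an $F$-conjugacy class meets $A$ in finitely many $A$-classes: there is only one unless they are classes of powers of $c$ or $c'$. Hence $b(\Gamma_A)<b(\Gamma)$. ∎

### 6.2. The compact space

Let $\|T\|>0$ be the sum of the translation lengths of the words of length at most two. The space $\Delta=\{\|T\|=1\}$ is compact. Automorphisms act on trees by $\ell_{T\varphi}=\ell_T\circ\varphi$, and on $\Delta$ by $T*\varphi=T\varphi/\|T\varphi\|$.

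Let $T_0$ be the Cayley tree, and define
$$p\colon\Gamma\to\Delta,\qquad p(x)=T_0x/\|T_0x\|.$$
Thus $p(xs)=p(x)*s$. From now on $\mu$ refers to this map.

Let $\Delta_\Gamma\subseteq\Delta$ be the closed set of trees in which all periodic elements are elliptic. As $x\to\infty$ we have $\|T_0x\|\to\infty$, while periodic elements keep bounded length. So every neighborhood of $\Delta_\Gamma$ contains $p(x)$ for all but finitely many $x$. Making the exceptions into one more piece gives
$$\operatorname{asdim}\Gamma\le\mu(\Delta_\Gamma).\tag{2}$$

**Proposition 6.2.** *Let $K\subseteq\Delta_\Gamma$ be compact, and suppose that $\mathcal S(T)$ is the same nonempty set for all $T\in K$. Then $\mu(K)\le2m+1$.*

*Proof.* The stabilizer $H\le\Gamma$ of this finite set has asymptotic dimension at most $2m$, by Lemma 6.1(b). If $s\in\Gamma\setminus H$, then $K*s\cap K=\emptyset$. Given $r$, choose an open $U\supseteq K$ with $U*s\cap U=\emptyset$ for the finitely many such $s$ of length at most $r$. Every $r$-small subset of $p^{-1}U$ lies in one left coset of $H$. Partition the cosets by translating a partition of $H$. ∎

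## 7. The thick part

**Proposition 7.1.** *If $K\subseteq\Delta_\Gamma$ is compact and consists of trees without edges, then*
$$\mu(K)\le(2n-1)(8n^3+1)\cdot16n^3m.$$

The proof takes up the rest of this section. We first show that an initial segment of a ray, even if it is known only approximately, determines a group element.

### 7.1. Recognizing an element

**Lemma 7.2.** *Let $T$ have no edges, let $\tau$ be defined at $T$, and let $\varepsilon>0$. There are an element $c$ hyperbolic in $T$, an open neighborhood $V$ of $T$ in $\overline{cv}$, and $\kappa>0$ with the following property. Let $Y$ be a rescaling of $T_0$, and let $\varphi,\varphi'\in\mathrm{Aut}(F)$ satisfy $Y\varphi,Y\varphi'\in V$. If $\rho_Y^{\varphi\tau}$ and $\rho_Y^{\varphi'\tau}$ are pointwise $\kappa$-close on $[0,\varepsilon]$, then $\varphi(c)=\varphi'(c)$.*

*Proof.* Write $\rho=\rho_T^\tau$. Branch points are dense along $\rho$. By (T2) and (T3) there are finitely many orbits of directions at branch points. So on any subarc, two forward directions lie in one orbit.

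This gives a hyperbolic $c$, a number $\theta>0$ and a nondegenerate compact interval $J$ with $J,J+\theta\subseteq[0,\varepsilon]$, satisfying the first equation below. Repeating the argument inside $J$ gives $c',\theta',J'$ with $J',J'+\theta'\subseteq J$, satisfying the second:
$$c\rho(t)=\rho(t+\theta)\ \ (t\in J),\qquad c'\rho(t)=\rho(t+\theta')\ \ (t\in J').$$

Let $z$ generate the maximal cyclic group containing $c'$. Choose $\kappa$ with $10\kappa<\min(|J'|,\ell_T(z))$. Let $V$ consist of the trees at which $\tau$ is defined, $\ell(z)>4\kappa$, and both equations hold with error less than $\kappa$. This set is open by Lemma 5.2.

Put $\sigma=\rho_Y^{\varphi\tau}$, $u=\varphi(c)^{-1}\varphi'(c)$ and $w=\varphi(c')$. Then $u$ moves points of $\sigma(J)$ by at most $4\kappa$, and $w^{-1}uw$ moves points of $\sigma(J')$ by at most $6\kappa$.

Suppose that $u\ne1$. The axes of these two elements overlap in length at least $|J'|-6\kappa>4\kappa\ge\ell_Y(u)$. The action on $Y$ is free, so $w^{-1}uw=u^{\pm1}$. Hence $u\in\langle\varphi(z)\rangle$ and $\ell_Y(u)>4\kappa$, a contradiction. ∎

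### 7.2. Partial covers from rays

Say that $\tau_1,\dots,\tau_k$ *mark* a compact set $K\subseteq\Delta$ if they are defined on $K$ and the following holds whenever $\psi\in\mathrm{Aut}(F)$ and $K*\psi\cap K\ne\emptyset$. The triples $\psi\tau_i$ are defined on $K$, and there is $\varepsilon>0$ such that, for all $T\in K$ and all $i$, the ray $\rho_T^{\psi\tau_i}$ agrees on $[0,\varepsilon]$ with an $F$-translate of some $\rho_T^{\tau_j}$.

**Lemma 7.3.** *If a compact set $K\subseteq\Delta_\Gamma$ of trees without edges is marked by $k\ge1$ triples, then $\mu(K)\le2km$.*

*Proof.* Fix $r$, and let $S$ be the $r$-ball in $\Gamma$. Choose $\lambda>1$ with $\|Ts\|<\lambda\|T\|$ for all trees $T$ and all $s\in S$. Put
$$q(x)=\lfloor\log_\lambda\|T_0x\|\rfloor,\qquad\tilde p(x)=\lambda^{-q(x)}T_0x.$$
The function $q$ takes at most two values on an $r$-small set.

Let $S'=\{s\in S:K*s\cap K\ne\emptyset\}$. Choose lifts $\psi_s\in\mathrm{Aut}(F)$ of its elements, and an $\varepsilon$ that works for all of them. It also works on the compact set $\tilde K=[1,\lambda]K$.

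Apply Lemma 7.2 to $\tau_1$ and $\varepsilon$ at every point of $\tilde K$. We obtain a finite cover $V_1,\dots,V_A$ of $\tilde K$, elements $c_1,\dots,c_A$, and a common $\kappa$. No $c_a$ is periodic. By Lemma 6.1(a), for every $R$ there is $N(R)$ such that each left coset of each $\Gamma_{c_a}$ has a partition of $Rr$-multiplicity at most $m$, with pieces of at most $N(R)$ elements. Define
$$M_0=0,\quad R_a=2M_{a-1}+3,\quad M_a=R_aN(R_a)+2M_{a-1}+2,\quad\eta=\kappa/(2R_A).$$

Only now do we choose the open set $U\supseteq K$. By Lemma 5.2 and compactness, we can arrange that:

- $U*s\cap U=\emptyset$ for $s\in S\setminus S'$;
- $[1,\lambda]U\subseteq\bigcup V_a$;
- for $T\in[1,\lambda]U$ and $s\in S'$, each $\rho_T^{\psi_s\tau_i}$ is $\eta$-close on $[0,\varepsilon]$ to a translate of some $\rho_T^{\tau_j}$.

Make $Z=p^{-1}U$ into a graph by joining $x,y$ when $\operatorname{dist}(x,y)\le r$ and $q(x)=q(y)$. Write $\operatorname{dist}'$ for its path metric, so that $\operatorname{dist}\le r\operatorname{dist}'$.

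For $x\in Z$ choose a lift $\varphi_x$. Let $\sigma_i(x)$ be the restriction to $[0,\varepsilon]$ of the ray of $\varphi_x\tau_i$ in $\lambda^{-q(x)}T_0$. Changing the lift translates this segment. If $x,y$ are adjacent, each $\sigma_i(y)$ is $\eta$-close to a translate of some $\sigma_j(x)$. So if $\operatorname{dist}'(x,y)\le R_A$, then $\sigma_1(y)$ is $\kappa/2$-close to a translate of some $\sigma_j(x)$.

Let $Z_a=Z\cap\tilde p^{-1}V_a$. Let $B\subseteq Z_a$ be $R_a$-small for $\operatorname{dist}'$, and fix $x\in B$. If $y,y'\in B$ give the same index $j$, then Lemma 7.2, applied to suitable lifts, shows that $y\Gamma_{c_a}=y'\Gamma_{c_a}$. Hence $B$ meets at most $k$ cosets.

Restrict the partitions of these cosets, for $R=R_a$, to $Z_a$. Split each piece into the classes of the equivalence relation generated on it by $\operatorname{dist}'\le R_a$. For $\operatorname{dist}'$, the result has mesh at most $R_aN(R_a)$ and $R_a$-multiplicity at most $km$.

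By Lemma 2.1 and induction, $Z_1\cup\dots\cup Z_a$ has a partition of mesh at most $M_a$ and $1$-multiplicity at most $km$ for $\operatorname{dist}'$. Take $a=A$. The resulting partition of $Z$ has finite mesh in $\Gamma$. An $r$-small subset of $Z$ is a union of two sets that are $1$-small for $\operatorname{dist}'$, so it meets at most $2km$ pieces. ∎

### 7.3. Verification of the strata axiom

Write $\mathrm{Ell}(T)$ for the set of elliptic elements.

**Lemma 7.4.** *If $K$ is as in Proposition 7.1 and $\mathrm{Ell}$ is constant on $K$, then $\mu(K)\le(8n^3+1)\cdot16n^3m$.*

*Proof.* We define a set $\mathcal T$ of triples, and what it means for two of them to *agree* up to a given length.

If the actions are free, $\mathcal T$ consists of all triples, and agreement refers to all three legs.

Otherwise $\mathcal T$ consists of the triples $(g,cgc^{-1},c^2gc^{-2})$ with $g$ hyperbolic and $c\ne1$ elliptic, and agreement refers to the first leg only. By (T3), the legs of such a triple start at the unique fixed point of $c$.

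In both cases $\mathcal T$ is nonempty and defined on $K$. It is preserved by every $\psi$ with $K*\psi\cap K\ne\emptyset$.

For $t\ge0$, agreement beyond length $t$ is an open condition on $K$. In the free case, suppose that the legs agree up to $t_1>t$. In a nearby tree, the corresponding points at time $t_1$ are at distance less than $t_1-t$. The two medians then coincide, and the legs agree beyond $t$. In the other case, the fixed points of $c$ and $c'$ coincide exactly when $cc'$ is elliptic, and this does not depend on $T\in K$. The overlap of two rays with a common origin varies continuously by Lemma 5.2.

Call two triples *equivalent at $T$* if one agrees with a conjugate of the other up to some positive length. Let $\nu(T)$ be the number of classes. By (T2), it is at most $\sum v(v-1)(v-2)\le8n^3$ in the free case, and at most $2n-2$ otherwise.

For $\tau_1,\dots,\tau_k\in\mathcal T$, let $C$ be the closed set on which they are pairwise inequivalent. The pairs $(C,k)$ satisfy (S1) and (S2). On a compact $K'\subseteq C\cap\nu^{-1}(k)$, a given $\tau\in\mathcal T$ is equivalent at each tree to some $\tau_j$. By openness and compactness, the length of agreement can be bounded below on $K'$. Thus the $\tau_i$ mark $K'$.

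Lemma 7.3 gives (S3) with the bound $16n^3m$. Now apply Proposition 1.2. ∎

*Proof of Proposition 7.1.* Put $\nu(T)=\sum(2\operatorname{rk}F_y-1)$, summing over orbits of points with $F_y\ne1$. By (T2), $\nu\le2n-2$ and there are only countably many possibilities for $\mathrm{Ell}(T)$.

We claim that $\mathrm{Ell}(T)\subseteq\mathrm{Ell}(T')$ implies $\nu(T)\le\nu(T')$, with equality only if the two sets agree. Each nontrivial point stabilizer of $T$ is finitely generated and consists of elements elliptic in $T'$. It therefore lies in a unique point stabilizer $B$ of $T'$. The $F$-orbits assigned to the conjugacy class of $B$ correspond to the $B$-orbits of points $y\in T$ with $1\ne F_y\le B$.

If $B$ fixes a point of $T$, there is exactly one such point, and its stabilizer is $B$. Otherwise these points lie in the minimal $B$-subtree of $T$, because arc stabilizers are trivial. They then contribute at most $2\operatorname{rk}B-2$ to $\nu(T)$. This follows from (T2) for $B$ when $\operatorname{rk}B\ge2$, and there are no such points when $B$ is cyclic. As $B$ contributes $2\operatorname{rk}B-1$ to $\nu(T')$, the claim follows.

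Consequently the pairs
$$\bigl(\{T'\in K:\mathrm{Ell}(T')\supseteq\mathrm{Ell}(T)\},\ \nu(T)\bigr),\qquad T\in K,$$
satisfy (S1) and (S2), and Lemma 7.4 supplies (S3). Proposition 1.2 finishes the proof. ∎

## 8. The asymptotic dimension of $\mathrm{Aut}(F_n)$

**Proposition 8.1.** *The group $\mathrm{Out}(F_n)$ has finite asymptotic dimension.*

*Proof.* We show by induction that the asymptotic dimension is uniformly bounded on groups of each complexity. In rank one all groups are finite. For the inductive step, choose $m$ as in Section 6.

On $\Delta_\Gamma$ put $\nu(T)=|\mathcal S(T)|$. Use the pair $(\Delta_\Gamma,0)$, and the pairs
$$\Bigl(\Delta_\Gamma\cap\bigcap_{i=1}^kC(\Sigma_i,j_i),\ k\Bigr)$$
for distinct splittings $\Sigma_1,\dots,\Sigma_k$. Lemma 5.1 gives (S1), (S2) and $\nu\le3n-3$. Condition (S3) is Proposition 7.1 for $k=0$ and Proposition 6.2 for $k\ge1$. Proposition 1.2 and (2) bound $\operatorname{asdim}\Gamma$ in terms of $n$ and $m$. ∎

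*Proof of Theorem A.* Let $a_1,\dots,a_n$ be a basis of $F_n$. The automorphisms that fix $a_1$ and send $a_i$ to $a_1^{k_i}a_ia_1^{l_i}$ for $i\ge2$ form a copy of $\mathbb Z^{2n-2}$. Its image in $\mathrm{Out}(F_n)$ has rank $2n-3$. This gives both lower bounds.

By Culler–Vogtmann [CV], $\mathrm{Out}(F_n)$ has a finite index subgroup $Q$ of type FP with $\operatorname{cd}Q=2n-3$. Proposition 8.1 and Theorem B(a) give $\operatorname{asdim}Q\le2n-2$.

The preimage $G$ of $Q$ in $\mathrm{Aut}(F_n)$ is an extension of $Q$ with kernel $F_n$. So it has finite asymptotic dimension and $\operatorname{cd}G\le2n-2$. The abelian subgroup above shows that $\operatorname{cd}G=2n-2$. By Lemma 4.3, $G$ is arboreal, and Theorem B(b) gives $\operatorname{asdim}G=2n-2$. ∎

**Remark 8.2.** Let $G$ be of type FP and finite asymptotic dimension. Lemma 4.3 and Theorem B give $\operatorname{asdim}(G\times\mathbb Z)=\operatorname{cd}G+1$. The question left open for $\mathrm{Out}(F_n)$ is therefore whether taking the product with $\mathbb Z$ raises its asymptotic dimension. For general metric spaces it need not [Dr].
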